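\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{theorem*}{Theorem}

\def\N{\mathbb N}
\def\E{\mathbf E}
\def\Pr{\mathbf P}
\def\X{\mathcal X}
\def\A{\mathcal A}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\ind{\mathbf 1}
\newcommand{\rs}[1]{\E\sum\nolimits^{\circ}_{#1}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The M\'ezard--Parisi ansatz and exchangeability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hierarchical description of the Gibbs measures of diluted spin glasses was proposed by M\'ezard and Parisi in \cite{MP}. We prove that, after an explicit perturbation which does not change the limiting free energy, every limit of the Gibbs measures has exactly this form. No assumption is made on the number of steps of replica symmetry breaking. As in the theory of multigraph limits of Kolossv\'ary and R\'ath \cite{KR}, the limit object is extracted from an infinite exchangeable array. The main step is a representation theorem for arrays satisfying the multi-replica form of the Ghirlanda--Guerra identities.
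\end{abstract}

\tableofcontents

\section{Introduction}

A diluted spin glass is a spin system on a sparse random graph or hypergraph, such as the Viana--Bray model, random $K$-SAT or the Potts antiferromagnet. Its Gibbs measure is observed through independent samples $\sigma^1,\sigma^2,\dots$, called \emph{replicas}, and through their \emph{multi-overlaps} $N^{-1}\sum_i\sigma_i^1\cdots\sigma_i^n$. The \emph{M\'ezard--Parisi ansatz} \cite{MP} predicts the joint limit law of all these quantities. The replicas should sit at the leaves of a Ruelle cascade. Given this tree, the sites should be independent copies of one branching process running along it. The rule of the process should be the same in every branch, which is known as the \emph{reproducibility hypothesis}.

In \cite{Pfinite} Panchenko proved the ansatz, after a small modification of the Hamiltonian, for those limits whose overlap takes finitely many values. He left open the description of the general limit, with full replica symmetry breaking. The formula for the free energy predicted in \cite{MP} has recently been proved for classes of diluted models in \cite{OAI} and \cite{P26}. The structure obtained in \cite{P26} for this purpose is an approximate one.

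In this paper we give the exact description of the general limit.

\begin{itemize}
\item In {\bf Section \ref{s:def}} we define the limit object, which is a random variable on a filtered probability space. Theorem \ref{t:main} gives equivalent characterizations of the arrays generated by such objects. Theorem \ref{t:gibbs} says that every limit of perturbed Gibbs measures is of this kind, and that its multi-overlaps are functions of one explicit two-replica overlap.

\item In {\bf Section \ref{s:arrays}} we study the clusters of replicas. We define the centre of a cluster, and show that inside a multi-overlap a centre can be swapped with a suitably placed new replica.

\item In {\bf Section \ref{s:ext}} we prove that the identities characterizing our arrays survive when the centres are added to the array as new spins. This is the heart of the argument. New spins may reveal new clusters, so the step has to be repeated infinitely often.

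\item In {\bf Sections \ref{s:proof1} and \ref{s:proof2}} we prove the two theorems. As an application we obtain the M\'ezard--Parisi formula for the Potts antiferromagnet, together with the existence of an optimal order parameter.
\end{itemize}

Our results hold for every finite spin space and at every positive temperature, and they use no convexity of the model. Like the earlier structure theorems, they concern perturbed Gibbs measures. We do not prove that the limit is unique, or that the perturbation can be omitted.

\medskip
Several of our ideas have precedents.

The plan is taken from \cite{KR}, which builds on \cite{Al} and \cite{DJ}. There a limit is identified with an exchangeable array, each index receives a latent variable defined through infinitely many auxiliary indices, and conditional independence is proved by swapping true indices with auxiliary ones. Our centres play the role of these latent variables.

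Exchangeable spin arrays were introduced into the study of diluted models in \cite{Pspin}. In \cite{AP} and \cite{Phier} they were given a hierarchical representation in which each vertex of the tree carries a random label shared by all sites. Reproducibility amounts to removing these labels. Our Lemma \ref{l:indep} is a version of the independence statement of \cite{Phier}. We use the ultrametricity theorem \cite{Pultra} as a black box, and Lemma \ref{l:levels}(i) is a form of the synchronization mechanism of \cite{Pmulti}.

The identities we start from extend those of Ghirlanda and Guerra \cite{GG}, and we borrow their name from Parisi \cite{Pa}. Related identities for multi-overlaps appear in \cite{FLT}, and were used in \cite{BP} to prove concentration of multi-overlaps in a replica symmetric setting. Closing a family of random variables under products and conditional expectations is the construction behind the adapted distributions of Hoover and Keisler \cite{HK}.

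\section{Definitions, statement of Theorems \ref{t:main} and \ref{t:gibbs}}\label{s:def}

The elements of $\N=\{1,2,\dots\}$ are called \emph{labels}. We write $[n]$ both for the set $\{1,\dots,n\}$ and for the tuple $(1,\dots,n)$. Let $\X$ be a compact metric space. Points of $\X^\N$ are written $x=(x^1,x^2,\dots)$, and $\rho(f)=\int f\,d\rho$.

\begin{definition}
A \emph{replica measure} on $\X$ is a random probability measure $\rho$ on $\X^\N$ whose law is invariant under finite permutations of the coordinates.
\end{definition}

Sampling independent rows from $\rho$ gives an array whose rows (sites) and columns (replicas) are separately exchangeable. By de Finetti's theorem every such array arises in this way.

For $a\in\N^k$ let $\rho_a$ be the image of $\rho$ under $x\mapsto(x^{a_1},\dots,x^{a_k})$, and let $\F_n=\sigma(\rho_{[n]})$. A \emph{kernel} of order $k$ is a family of random variables $K(a)$, $a\in\N^k$, given by one bounded Borel function of $\rho_a$ and of the pattern of equalities among $a_1,\dots,a_k$.

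Let $K$ be a kernel of order $n+k$. By exchangeability, $\E\sum_{b\in[M]^k}K([n],b)$ is a polynomial in $M$ for $M\ge n$. We call its value at $M=0$ a \emph{replica sum} and denote it by $\rs{b}K([n],b)$. For a single summation variable,
\begin{equation}\label{e:one}
\rs{c}K([n],c)=\E\Big(\sum_{c\le n}K([n],c)-nK([n],n+1)\Big).
\end{equation}
A replica sum does not change if unused labels are added to $[n]$, or if the summation variables are permuted. It can be computed by expanding one variable at a time as in \eqref{e:one}, in any order, each expanded variable becoming a fixed label in the remaining sum. All three facts are identities between polynomials which hold for large $M$. In particular, a replica sum is a finite linear combination of ordinary expectations.

\begin{definition}
A replica measure is \emph{replica equivalent} if for all $n\ge1$, $k\ge0$ and all kernels $\Phi$ and $K$ of orders $n$ and $k+1$,
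\begin{equation}\label{e:RE}
\rs{b}\Phi([n])K(1,b)=\E\Phi([n])\cdot\rs{b}K(1,b).
\end{equation}
\end{definition}

Now we describe the limit objects. Let $T_{ll'}=e^{-\tau_{ll'}}$, where $\tau_{ll'}$ is the time at which $l$ and $l'$ merge in the Bolthausen--Sznitman coalescent \cite{BS}. This is the overlap array of the continuous Ruelle cascade. It is exchangeable, $T_{ll}=1$, each $\{T_{ll'}\ge t\}$ is an equivalence relation, and for $l\le n$ and $t\in[0,1]$,
\begin{equation}\label{e:T}
\Pr\big(T_{l,n+1}\ge t\,\big|\,T|_{[n]}\big)=\frac{|\{l'\le n:T_{ll'}\ge t\}|-t}{n}.
\end{equation}
In particular $T_{12}$ is uniform on $[0,1]$.

\begin{definition}
An \emph{order parameter} consists of a standard Borel probability space $(\Omega,\nu)$, an increasing family $(\G_t)_{0\le t<1}$ of sub-$\sigma$-algebras, and a measurable map $s:\Omega\to\X$.

Given $T$, define a measure $\nu^T$ on $\Omega^\N$ as follows. The point $\omega^1$ has law $\nu$. Given $\omega^1,\dots,\omega^n$, the point $\omega^{n+1}$ has law $\nu(\,\cdot\mid\G_t)(\omega^l)$, where $t=T_{l,n+1}=\max_{l'\le n}T_{l',n+1}$. The image of $\nu^T$ under $(\omega^l)_l\mapsto(s(\omega^l))_l$ is called a \emph{M\'ezard--Parisi measure}.
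\end{definition}

Thus $T$ is the only randomness in a M\'ezard--Parisi measure. Its integrals are computed from the leaves to the root. Given bounded functions $f_l$ on $\Omega$, put $F_{\{l\}}=f_l$. For a finite set $B$ with $|B|\ge2$, let $t$ be the minimum of $T$ on $B\times B$, and let $B_1,\dots,B_d$ be the classes of the relation $\{T>t\}$ on $B$. Then
\begin{equation}\label{e:tree}
F_B:=\prod_{j\le d}\nu(F_{B_j}\mid\G_t),\qquad
\nu^T\Big(\prod_{l\le n}f_l(\omega^l)\Big)=\nu(F_{[n]}).
\end{equation}
This follows by induction: integrating out $\omega^{n+1}$ multiplies $f_l$ by $\nu(f_{n+1}\mid\G_t)$, a factor which can be pulled out of all conditional expectations at times $\ge t$. By \eqref{e:tree}, the construction does not depend on the order of the labels or on the choice of the maximizer $l$. The projections $\nu(\,\cdot\mid\G_t)$ on $L^2(\nu)$ are strongly continuous in $t$ outside a countable set, so $\nu^T$ is measurable in $T$.

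An order parameter has \emph{finitely many steps} if $\Omega=[0,1]^{\{0,\dots,r+1\}}$ with Lebesgue measure and, for some $0=t_0<\dots<t_r<1$, the $\sigma$-algebra $\G_t$ is generated by the coordinates $p\le r$ with $t_p\le t$. This is the usual ansatz with $r$ steps of replica symmetry breaking. The last coordinate is the thermal noise inside a pure state.

\begin{theorem}\label{t:main}
The following properties of a replica measure $\rho$ on $\X$ are equivalent.
\begin{enumerate}[(a)]
\item $\rho$ is replica equivalent.
\item $\rho$ has the law of a M\'ezard--Parisi measure.
\item $\rho$ is a limit in law of M\'ezard--Parisi measures with finitely many steps.
\end{enumerate}
\end{theorem}
The proof is given in Section \ref{s:proof1}.

\medskip
Let $\Sigma$ be a finite set, and let $H_N$ be random functions on $\Sigma^N$ such that
\begin{equation}\label{e:var}
\operatorname{Var}\Big(\log\sum_\sigma e^{H_N(\sigma)+f(\sigma)}\Big)\le CN
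\quad\text{for all $N$ and all non-random $f$.}
\end{equation}
This holds when $H_N$ is a sum of a Poisson number, with mean $O(N)$, of i.i.d.\ uniformly bounded terms, by the Poincar\'e inequality for Poisson processes. It also holds for bounded interactions on a regular configuration model, by Azuma's inequality.

List all pairs of rational-valued functions $\theta,\chi:\Sigma^p\to[-\frac1{10},\frac1{10}]$, $p\in\N$, in a sequence $(\theta_j,\chi_j)_{j\in\N}$ in which every pair occurs infinitely often. Let $p_j$ be the arity of the $j$th pair and $\gamma_{N,j}=2^{-j}p_j^{-1}N^{3/4}$. Let $\mathcal I_j$ be a list of $\mathrm{Poisson}(\gamma_{N,j})$ uniform elements of $[N]^{p_j}$, all choices being independent of each other and of $H_N$. For $u\in[0,1]^\N$ put
\[
h_N(\sigma)=\sum_j\sum_{I\in\mathcal I_j}\Big(\theta_j+\frac{u_j}{j}\chi_j\Big)(\sigma_I).
\]
Since $\E\max|h_N|\le N^{3/4}$, this term does not affect the limiting free energy.

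Let $\sigma^1,\sigma^2,\dots$ be independent samples from the measure proportional to $e^{H_N+h_N}$. Define a replica measure on $\Sigma$ and the \emph{clause overlap} by
\[
\rho^N=\frac1N\sum_{i\le N}\delta_{(\sigma^l_i)_{l\in\N}},\qquad
O^N=\sum_j2^{-j}O^{N,j},\qquad
O^{N,j}_{ll'}=\frac1{\gamma_{N,j}}\sum_{I\in\mathcal I_j}\chi_j(\sigma^l_I)\chi_j(\sigma^{l'}_I).
\]

\begin{theorem}\label{t:gibbs}
Assume \eqref{e:var}. There are sets $U_N\subseteq[0,1]^\N$, whose product Lebesgue measure tends to $1$, with the following property. If $u=u^N\in U_N$, then every subsequential limit in law $(\rho,O)$ of $(\rho^N,O^N)$ satisfies:
\begin{enumerate}[(i)]
\item $\rho$ has the law of a M\'ezard--Parisi measure.
\item $O$ is ultrametric and satisfies the Ghirlanda--Guerra identities. For each $n$, the measure $\rho_{[n]}$ is almost surely a non-random function of $(O_{ll'})_{l<l'\le n}$.
\item Let $\Sigma=\{-1,1\}$ and $R_{ll'}=\rho(x^lx^{l'})$. If the law of $R_{12}$ has no atom below the maximum of its support, then $\rho_{[n]}$ is also a non-random function of $(R_{ll'})_{l<l'\le n}$.
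\end{enumerate}
\end{theorem}
The proof is given in Section \ref{s:proof2}.

The identities \eqref{e:RE} alone cannot give (iii) without its hypothesis. Let $A\in\{0,1\}$ and $\varepsilon\in\{-1,1\}$ be independent and uniform, and let $s\in\{-1,1\}$ have conditional mean $A\varepsilon$. Let the filtration reveal $A$ at time $1/3$ and $\varepsilon$ at time $2/3$. If $T_{12},T_{34}\ge2/3>T_{13}$, then $R_{12}=R_{34}=1/2$ and the other four overlaps vanish. But $\rho(x^1x^2x^3x^4)$ equals $1/4$ or $1/2$, according as $T_{13}<1/3$ or not. This is why our proof refines the tree as it goes.

\medskip
Finally we state the application. Let $\psi(a,b)=1-\kappa\ind[a=b]$ on $\Sigma^2$, with $0<\kappa<1$. The Potts antiferromagnet is $H_N(\sigma)=\sum\log\psi(\sigma_i,\sigma_j)$, summed over $\mathrm{Poisson}(\lambda N)$ independent uniform pairs $(i,j)\in[N]^2$. Given a replica measure $\rho$ on $\Sigma$, sample an array from it. Let $\av{\cdot}$ denote integration of a column $(\sigma_k)_{k\in\N}$ with respect to the de Finetti measure of the columns. With independent Poisson variables $P$ and $P'$ of means $2\lambda$ and $\lambda$, put
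\[
Y=\sum_{a\in\Sigma}\prod_{k\le P}\psi(a,\sigma_k),\qquad
Y'=\prod_{k\le P'}\psi(\sigma_{2k-1},\sigma_{2k}),
\]
and $\mathcal P(\rho)=\E\log\av{Y}-\E\log\av{Y'}$.

\begin{corollary}\label{c:potts}
For the Potts antiferromagnet, $N^{-1}\E\log\sum_\sigma e^{H_N(\sigma)}$ converges to the infimum of $\mathcal P$ over M\'ezard--Parisi measures with finitely many steps. This value is attained by some order parameter.
\end{corollary}
The proof is given in Subsection \ref{s:potts}.

\section{Replica equivalent arrays}\label{s:arrays}

Throughout this section and the next, $\rho$ is replica equivalent. The case $k=0$ of \eqref{e:RE} shows that $\nu:=\rho_{[1]}$ is non-random. The case $k=1$ then gives the Ghirlanda--Guerra identities: for every kernel $K$ of order two,
\begin{equation}\label{e:GG}
n\,\E\big(K(1,n+1)\mid\F_n\big)=\E K(1,2)+\sum_{l=2}^nK(1,l).
\end{equation}
We use the following result, in the form obtained by combining it with the Dovbysh--Sudakov representation (see \cite{Pbook}).

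\begin{theorem*}[Panchenko \cite{Pultra}]
Let $(Q_{ll'})$ be a bounded, symmetric, positive semidefinite, jointly exchangeable array. Suppose that for every $n\ge2$ the conditional law of $Q_{1,n+1}$ given $(Q_{ll'})_{l<l'\le n}$ is $\frac1n\big(\mathrm{Law}(Q_{12})+\sum_{l=2}^n\delta_{Q_{1l}}\big)$. Then $Q_{23}\ge\min(Q_{12},Q_{13})$ almost surely.
\end{theorem*}

\subsection{Levels}

\begin{definition}
A \emph{level} of $\rho$ is a random equivalence relation $\sim$ on $\N$ such that $\ind[l\sim l']$ is a kernel. Its \emph{parameter} is $\Pr(1\not\sim2)$.
\end{definition}
The relation with one class and the equality relation are levels, with parameters $0$ and $1$.

\begin{lemma}\label{l:levels}
\begin{enumerate}[(i)]
\item Of any two levels, one almost surely refines the other. Hence a level is determined by its parameter $m$. We denote it by $\sim_m$; it becomes finer as $m$ grows.
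\item Let $Q$ be a bounded, symmetric, positive semidefinite, jointly exchangeable array which agrees with a kernel off the diagonal. For every $r$, the relation ``$l=l'$ or $Q_{ll'}\ge r$'' is a level.
\item For every level and every $l\le n$,
\begin{equation}\label{e:pred}
\Pr(n+1\sim_ml\mid\F_n)=\frac{|\{l'\le n:l'\sim_ml\}|-m}{n}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (iii) is \eqref{e:GG}, and (ii) follows from \eqref{e:GG} and Panchenko's theorem.

For (i), let $\sim$ and $\approx$ be levels. Suppose that both $\{1\sim2,\,1\not\approx2\}$ and $\{1\not\sim3,\,1\approx3\}$ have positive probability. By \eqref{e:GG} with $n=2$, so does their intersection. On it, $2\not\sim3$ and $2\not\approx3$. The positive semidefinite kernel $Q_{ll'}=\ind[l\sim l']+\ind[l\approx l']$ then has $Q_{12}=Q_{13}=1$ and $Q_{23}=0$, contradicting Panchenko's theorem.
\end{proof}

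Let $m<m'$ be parameters of levels, let $S$ be a finite set of labels, and let $l\in S$. A label $c$ is \emph{$(m,m')$-free at $l$ over $S$} if $c\sim_ml$ and $c\not\sim_{m'}l'$ for all $l'\in S$. Let $d\ge1$ be the number of $m'$-classes which meet $S$ and lie in the $m$-class of $l$. For $S=[n]$, subtracting $d$ instances of \eqref{e:pred} at $m'$ from the instance at $m$ gives
\begin{equation}\label{e:free}
\Pr(n+1\text{ is free}\mid\F_n)=\frac{dm'-m}{n}\ge\frac{m'-m}{n}.
\end{equation}
By the conditional Borel--Cantelli lemma, every $m$-class contains infinitely many $m'$-classes almost surely.

\subsection{Centres}

For $\varphi\in C(\X)$ put $Q^\varphi_{ll'}=\rho\big(\varphi(x^l)\varphi(x^{l'})\big)$. A \emph{frame} is a pair $(\A,D)$ of the following kind. The set $\A$ is a countable dense subalgebra of $C(\X)$ over $\mathbb Q$ containing $1$. The set $D$ is a countable set of parameters of levels. It contains $0$, $1$ and the parameters of the levels $\{Q^\varphi\ge r\}$ for all $\varphi\in\A$ and $r\in\mathbb Q$. Fix a frame.

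For $\varphi\in\A$ and $m\in D\setminus\{1\}$, let $r_m$ be the essential infimum of $Q^\varphi_{12}$ on $\{1\sim_m2\}$. A pair $m<m'$ in $D$ is an \emph{$\eta$-window} for $\varphi$ if $Q^\varphi_{12}\le r_m+\eta$ almost surely on $\{1\sim_m2,\ 1\not\sim_{m'}2\}$.

\begin{definition}
The \emph{centre} $z^l(\varphi,m)$ is the element of least norm in the closed convex hull of $\{\varphi(x^b):b\sim_ml\}$ in $L^2(\rho)$.
\end{definition}
The centre is bounded by $\|\varphi\|_\infty$ and depends on $l$ only through its $m$-class.

\begin{lemma}\label{l:centre}
Let $\varphi\in\A$ and $\eta>0$.
\begin{enumerate}[(i)]
\item There is a finite set $\Lambda(\varphi,\eta)\subseteq D$, containing $0$ and $1$, such that a pair $m<m'$ in $D$ is an $\eta$-window whenever no point of $\Lambda(\varphi,\eta)$ lies strictly between $m$ and $m'$.
\item Let $(m,m')$ be an $\eta$-window. Almost surely, whenever $c_1,\dots,c_M$ lie in distinct $m'$-classes inside the $m$-class of $l$,
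\begin{equation}\label{e:avg}
\Big\|\frac1M\sum_{j\le M}\varphi(x^{c_j})-z^l(\varphi,m)\Big\|^2_{L^2(\rho)}\le\eta+\frac{2\|\varphi\|_\infty^2}{M}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a finite set of rationals meeting every interval $(r,r+\eta]$ with $|r|\le\|\varphi\|^2_\infty$. Let $\Lambda(\varphi,\eta)$ consist of $0$, $1$ and the parameters of the corresponding levels. Given $m<m'$ as in the statement, choose one of these rationals $r\in(r_m,r_m+\eta]$. The event $\{1\sim_m2\}$ is not almost surely contained in $\{Q^\varphi_{12}\ge r\}$. So the parameter of the latter level exceeds $m$, and is therefore at least $m'$. Thus $Q_{12}^\varphi<r$ on $\{1\not\sim_{m'}2\}$.

(ii) Write $z$ for the centre and $y$ for the average. All vectors $\varphi(x^b)$ have squared norm $\nu(\varphi^2)$, which is at least $r_m$ by the Cauchy--Schwarz inequality. Hence all inner products within the $m$-class are at least $r_m$, and $\|z\|^2\ge r_m$. On the other hand $\|y\|^2\le r_m+\eta+2\|\varphi\|^2_\infty/M$. Since $z$ has least norm in a convex set containing $y$, we have $\|y-z\|^2\le\|y\|^2-\|z\|^2$.
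\end{proof}

\subsection{Swapping a centre with a replica}

An \emph{extension} of $\rho$ is a replica measure $\rho'$ on a compact metric space $\X\times\mathcal Y$ whose projection to $\X^\N$ is $\rho$. Put $\F'_n=\sigma(\rho'_{[n]})$. We call the extension \emph{admissible} if \eqref{e:pred} holds with $\F'_n$ in place of $\F_n$ for every $m\in D$. We regard $\rho$ as an admissible extension of itself.

\begin{lemma}\label{l:indep}
Let $\rho'$ be admissible, let $\Lambda\subseteq D$ be finite, and let $\Pi=(\sim_m)_{m\in\Lambda}$. For a tuple $a$ of distinct labels, the conditional law of $\rho'_a$ given $\Pi$ depends only on the pattern which $\Pi$ induces on $a$. The same holds if $a$ is chosen as a function of $\Pi$.
\end{lemma}

\begin{proof}
The classes of $\Pi|_{[n]}$ are nested. The position of $n+1$ is described by the largest $m\in\Lambda$ at which it joins one of them, together with that class. The probabilities of these alternatives are obtained from \eqref{e:pred} by subtraction. So the law of $\Pi|_{[n+1]}$ given $\F'_n$ depends only on $\Pi|_{[n]}$.

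By induction the same is true of $\Pi|_{[n']}$ for all $n'>n$. Thus $\F'_n$ and $\Pi$ are conditionally independent given $\Pi|_{[n]}$. This is the claim for $a=[n]$, and exchangeability gives it for every fixed $a$. For a random $a$, split according to its countably many values.
\end{proof}

\begin{lemma}[Swapping Lemma]\label{l:swap}
Let $\rho'$ be admissible and let $(m,m')$ be an $\eta$-window for $\varphi\in\A$. Let $\pi$ be a continuous function of the first $n$ coordinates of $(\X\times\mathcal Y)^\N$. Almost surely on the event that $n+1$ is $(m,m')$-free at $l$ over $[n]$,
\[
\big|\rho'\big(\varphi(x^{n+1})\,\pi\big)-\rho'\big(z^l(\varphi,m)\,\pi\big)\big|\le\sqrt\eta\,\|\pi\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $c_1<c_2<\dots$ be the least elements of those $m'$-classes inside the $m$-class of $l$ which do not meet $[n]$. Put $V_j=\rho'(\varphi(x^{c_j})\pi)$. For distinct $j_1,\dots,j_M$, the pattern of $\Pi=(\sim_m,\sim_{m'})$ on $([n],c_{j_1},\dots,c_{j_M})$ does not depend on these indices. By Lemma \ref{l:indep} the sequence $(V_j)$ is exchangeable. By de Finetti's theorem,
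\[
\liminf_jV_j\le V_1\le\limsup_jV_j\quad\text{almost surely.}
\]
By \eqref{e:avg}, the average of any $M$ of the $V_j$ differs from $\rho'(z^l(\varphi,m)\pi)$ by at most $(\eta+2\|\varphi\|_\infty^2/M)^{1/2}\|\pi\|_\infty$. Hence the lower and upper limits, and so also $V_1$, are within $\sqrt\eta\,\|\pi\|_\infty$ of this number. On the event in the statement, $c_1=n+1$.
\end{proof}

\section{An extension theorem for replica equivalent arrays}\label{s:ext}

Let $\mathcal Y$ be the product of the intervals $[-\|\varphi\|_\infty,\|\varphi\|_\infty]$ over all $\varphi\in\A$ and $m\in D\setminus\{1\}$. In this section $\rho'$ denotes the image of $\rho$ under
\[
x\longmapsto\Big(x^l,\ \big(z^l(\varphi,m)(x)\big)_{\varphi,m}\Big)_{l\in\N}.
\]
By Lemma \ref{l:centre}, each centre is a limit of averages over measurably chosen labels. So $\rho'$ is a measurable function of $\rho$. The construction commutes with permutations of the labels, hence $\rho'$ is an extension of $\rho$.

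\begin{theorem}\label{t:ext}
The extension $\rho'$ is replica equivalent.
\end{theorem}

\subsection{Preliminaries}

A \emph{monomial} $W(a)$ is a kernel of $\rho$ multiplied by finitely many integrals $\rho'(\cdots)$, where each integrand is a finite product of factors $\varphi(x^{a_i})$ and $z^{a_i}(\varphi,m)$. Its \emph{degree} is the total number of factors of the second kind. A monomial of degree zero is a kernel of $\rho$. Monomials are closed under products, and by the Stone--Weierstrass theorem they generate $\sigma(\rho'_a)$. By the monotone class theorem, it suffices to check the linear identities below on monomials.

\begin{lemma}\label{l:adm}
The extension $\rho'$ is admissible.
\end{lemma}

\begin{proof}
Fix $m\in D$ and $l\le n$, and let $\Delta$ be $\ind[n+1\sim_ml]$ minus the right-hand side of \eqref{e:pred}. We have to show that $\E(W\Delta)=0$ for each monomial $W=W([n])$.

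Fix $\eta$ and $M$. Let $\Lambda\subseteq D$ be a finite set containing $m$ and, for each centre $z^{l_1}(\varphi,m_1)$ in $W$, the point $m_1$ and the set $\Lambda(\varphi,\eta)$. Put $\Pi=(\sim_{m_2})_{m_2\in\Lambda}$.

For each such centre in turn, let $m_1'$ be the successor of $m_1$ in $\Lambda$ and choose $M$ labels one after another. Each is the least label which is $(m_1,m_1')$-free at $l_1$ over $[n]$ and all the labels chosen before. If $c$ is the new label, $e$ is an earlier one and $m_2\in\Lambda$, then $c\sim_{m_2}e$ if and only if $m_2\le m_1$ and $l_1\sim_{m_2}e$. So the chosen labels are functions of $\Pi$, and the pattern of $\Pi$ on $[n]$ together with them is a function of $\Pi|_{[n]}$.

Replace each centre in $W$ by the average over its $M$ labels, and call the result $\widetilde W$. By Lemma \ref{l:centre}, $|W-\widetilde W|\le C(\eta+1/M)^{1/2}$, with $C$ depending only on $W$. By Lemma \ref{l:indep} applied to $\rho$, the variable $\E(\widetilde W\mid\Pi)$ is a function of $\Pi|_{[n]}$. Since $\Delta$ is a function of $\Pi$, \eqref{e:pred} gives $\E(\widetilde W\Delta)=0$. Let $\eta\to0$ and $M\to\infty$.
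\end{proof}

The next lemma trades a centre for one more summation variable.

\begin{lemma}\label{l:subst}
Let $W(a)$ be a monomial of positive degree, and let $\eta>0$. There are a monomial $W_\eta(a,c)$ of smaller degree and a kernel $g(a,c)$ of $\rho$ such that
\begin{equation}\label{e:subst}
|W_\eta(a,c)-g(a,c)W(a)|\le C\sqrt\eta\,|g(a,c)|,\qquad\E|g(a,c)|\le1,
\end{equation}
where $C$ depends only on $W$. Moreover, for every admissible extension and every $a$ with entries in $[n]$,
\begin{equation}\label{e:mass}
\sum_{c\le n}g(a,c)-n\,\E\big(g(a,n+1)\mid\F'_n\big)=1.
\end{equation}
\end{lemma}

\begin{proof}
Pick a factor $z^{a_i}(\varphi,m)$ of $W$ and an $\eta$-window $(m,m')$ for $\varphi$. Let $S$ be the set of entries of $a$. Let $d$ be the number of $m'$-classes which meet $S$ and lie in the $m$-class of $a_i$. Put
\[
g(a,c)=\frac{\ind[c\text{ is $(m,m')$-free at $a_i$ over }S]}{m-dm'}.
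\]
The denominator is at most $m-m'<0$, so $g$ is a kernel of $\rho$. Let $W_\eta$ be $g$ times the expression obtained from $W$ by replacing the chosen factor with $\varphi(x^c)$.

The first bound in \eqref{e:subst} follows from Lemmas \ref{l:swap} and \ref{l:adm}. For $c\in S$ we have $g=0$, and for $c\notin S$, \eqref{e:free} gives $\E|g(a,c)|=1/|S|$.

The numerator of $g$ is the indicator of one $m$-class minus the indicators of $d$ of the $m'$-classes. By \eqref{e:pred}, the operation on the left of \eqref{e:mass} sends these indicators to $m$ and $m'$ respectively. This proves \eqref{e:mass}.
\end{proof}

The second bound in \eqref{e:subst} does not deteriorate as the window shrinks. This is what allows us to treat continuous overlap distributions.

\subsection{Proof of Theorem \ref{t:ext}}

By \eqref{e:one}, \eqref{e:subst} and \eqref{e:mass}, for every kernel $\Psi$ of $\rho'$ and every $a$ with entries in $[n]$,
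\begin{equation}\label{e:lim}
\lim_{\eta\to0}\rs{c}\Psi([n])W_\eta(a,c)=\E\,\Psi([n])W(a).
\end{equation}
We prove \eqref{e:RE} for monomials $\Phi$ and $K$ of all orders, by induction on the sum of their degrees. When the sum is zero, this is the replica equivalence of $\rho$.

Suppose that $K$ has positive degree. By the induction hypothesis,
\[
\rs{b,c}\Phi([n])K_\eta(1,b,c)=\E\Phi([n])\cdot\rs{b,c}K_\eta(1,b,c).
\]
On both sides expand the variables $b$ first, and apply \eqref{e:lim} to each of the finitely many resulting terms. The limit $\eta\to0$ is \eqref{e:RE}.

Suppose that $\Phi$ has positive degree. Expanding $c$ first and applying the induction hypothesis to each term, we get
\[
\rs{b,c}\Phi_\eta([n],c)K(1,b)=\rs{c}\Phi_\eta([n],c)\cdot\rs{b}K(1,b).
\]
By \eqref{e:lim}, the right-hand side tends to that of \eqref{e:RE}. If we expand $b$ first instead, \eqref{e:lim} shows that the left-hand side tends to that of \eqref{e:RE}.\qed

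\section{Proof of Theorem \ref{t:main}}\label{s:proof1}

\subsection{Proof of Theorem \ref{t:main}: $(a)\Rightarrow(b)$}\label{s:ab}

Start with $\rho^{(0)}=\rho$ and a frame $(\A_0,D_0)$. Let $\rho^{(j+1)}$ be the extension of $\rho^{(j)}$ given by Theorem \ref{t:ext}. Choose a frame $(\A_{j+1},D_{j+1})$ for it such that $D_{j+1}\supseteq D_j$, and such that $\A_{j+1}$ contains $\A_j$ and the new coordinate functions.

By Kolmogorov's extension theorem, the $\rho^{(j)}$ are projections of one replica measure $\hat\rho$ on a countable product $\Omega$ of compact spaces. It is a measurable function of $\rho$. It is replica equivalent by the monotone class theorem, and $\A=\bigcup\A_j$, $D=\bigcup D_j$ form a frame for it. We apply Section \ref{s:arrays} to $\hat\rho$, writing $\omega=(\omega^l)$ for points of $\Omega^\N$ and $\nu=\hat\rho_{[1]}$.

The measure $\hat\rho$ contains its own centres. That is, for all $\varphi\in\A$ and $m\in D\setminus\{1\}$ there is a coordinate function $Z_m\varphi$ on $\Omega$ such that
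\[
z^l(\varphi,m)=(Z_m\varphi)(\omega^l)\qquad\hat\rho\text{-almost everywhere.}
\]
For $t<1$ define $\G_t=\sigma(Z_m\varphi:\varphi\in\A,\ m\in D,\ m\le t)$, and let $s:\Omega\to\X$ be the projection. This is our order parameter.

First we show that
\begin{equation}\label{e:cond}
Z_m\varphi=\nu(\varphi\mid\G_m).
\end{equation}
Let $f$ be a finite product of generators of $\G_m$. If $c\sim_m1$, then $f(\omega^c)=f(\omega^1)$ almost everywhere, so $\hat\rho\big(\varphi(\omega^c)f(\omega^1)\big)=\nu(\varphi f)$. Passing to the closed convex hull gives $\nu(Z_m\varphi\cdot f)=\nu(\varphi f)$. This proves \eqref{e:cond}.

Next we add one replica. Let $J$ be the set of $m\in D$ such that $n+1\sim_ml$ for some $l\le n$. Since the levels are nested, $J$ is an initial segment of $D\setminus\{1\}$, and a single $l$ serves for all $m\in J$. Let $\G_J$ be the $\sigma$-algebra generated by the $\G_m$, $m\in J$.

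Fix $\varphi\in\A$ and a rational $\eta>0$. Put $\Lambda=\Lambda(\varphi,\eta)$ and $m'=\min(\Lambda\setminus J)$. For every $m\in J$ with $m\ge\max(\Lambda\cap J)$, the pair $(m,m')$ is an $\eta$-window, and $n+1$ is $(m,m')$-free at $l$ over $[n]$. There are only countably many windows, so Lemma \ref{l:swap} holds for all of them at once. Apply it and use \eqref{e:cond}. Let $m$ increase through $J$, using martingale convergence in $L^2(\nu)$, and then let $\eta\to0$. We obtain
\begin{equation}\label{e:leaf}
\hat\rho\big(\varphi(\omega^{n+1})\,\pi\big)=\hat\rho\big(\nu(\varphi\mid\G_J)(\omega^l)\,\pi\big).
\end{equation}
By separability, almost surely this holds for all $n$, all $\varphi\in C(\Omega)$ and all continuous $\pi=\pi(\omega^1,\dots,\omega^n)$. By induction on $n$, it follows that
\begin{equation}\label{e:det}
\hat\rho_{[n]}\text{ is a non-random function of the relations }(\sim_m)_{m\in D}\text{ on }[n].
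\end{equation}

As in the proof of Lemma \ref{l:indep}, the rule \eqref{e:pred} determines the law of $(\sim_m)_{m\in D}$. By \eqref{e:T}, the relations $\{T\ge m\}$ obey the same rule. So on an enlarged probability space there is a copy of $T$ such that, for all $m\in D$, $l\sim_ml'$ if and only if $T_{ll'}\ge m$.

With $t=\max_{l\le n}T_{l,n+1}$ we then have $J=D\cap[0,t]$ and $\G_J=\G_t$, and any maximizer can serve as $l$. Thus \eqref{e:leaf} is the recursion defining $\nu^T$. Hence $\hat\rho=\nu^T$, and $\rho$ is its image under $s$.

\subsection{Proof of Theorem \ref{t:main}: $(b)\Rightarrow(c)$}

Replace $\G_t$ by $\G_{\lfloor (r+1)t\rfloor/(r+1)}$. Almost surely, all off-diagonal entries of $T$ are points of strong continuity of $t\mapsto\nu(\,\cdot\mid\G_t)$. So the integrals \eqref{e:tree} for the new filtration converge to the old ones as $r\to\infty$.

It remains to put the new order parameter in product form. With $t_p=p/(r+1)$, each $\G_{t_p}$ is generated, up to null sets, by a real random variable $Y_p$. Generate $Y_0,\dots,Y_r,s$ one after another from their conditional laws, using a new uniform variable at each step. For functions of $(Y_0,\dots,Y_r,s)$, conditioning on the first $p+1$ uniform variables is the same as conditioning on $Y_0,\dots,Y_p$. So \eqref{e:tree} is unchanged when the $f_l$ are functions of $s$.

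\subsection{Proof of Theorem \ref{t:main}: $(c)\Rightarrow(a)$}

Let $D\subseteq[0,1]$ be a countable set containing $0$ and $1$. A \emph{$D$-function} $K(a)$ is a bounded Borel function of the indicators $\ind[T_{a_ia_{i'}}\ge m]$, $m\in D$. Replica sums of $D$-functions are defined as for kernels.

\begin{lemma}\label{l:sum}
For every $D$-function $K(a,b)$, with $a$ non-empty, there is a $D$-function $\overline K(a)$ such that
\begin{equation}\label{e:bar}
\rs{b}\Phi([n])K(a,b)=\E\,\Phi([n])\overline K(a)
\end{equation}
for all $D$-functions $\Phi$ and all $a$ with entries in $[n]$.
\end{lemma}

\begin{proof}
It is enough to treat a single summation variable $c$. Given the indicators on $[n]$, the operation in \eqref{e:one} integrates $K(a,\cdot)$ against a finite signed measure on the possible positions of $c$ relative to $a$. By \eqref{e:T}, this measure gives mass $m$ to each ball $\{T_{a_ic}\ge m\}$.

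The balls generate the $\sigma$-algebra of positions, and the ball with $m=0$ is the whole space. Two balls are nested or disjoint, in a way determined by the indicators on $a$. So the signed measure depends only on the indicators on $a$, and not on $n$.
\end{proof}

Take $D=\mathbb Q\cap[0,1]$. By \eqref{e:tree}, every kernel of a M\'ezard--Parisi measure is a $D$-function. For $a=(1)$ the function $\overline K(a)$ is constant, so \eqref{e:bar} gives \eqref{e:RE}. For continuous kernels, \eqref{e:RE} passes to limits in law. It then extends to all kernels by the monotone class theorem. This completes the proof of Theorem \ref{t:main}.

\section{Proof of Theorem \ref{t:gibbs}}\label{s:proof2}

In the next two subsections $\av{\cdot}$ is the average with respect to the perturbed Gibbs measure.

\subsection{Proof of Theorem \ref{t:gibbs} (i)}\label{s:i}

Put $A_j(\sigma)=\sum_{I\in\mathcal I_j}\chi_j(\sigma_I)$. Regard $F=\log\sum_\sigma e^{H_N+h_N}$ as a function of $u_j\in[-1,2]$, and let $f=\E F$. Then
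\[
F'=\av{A_j}/j,\qquad F''=\av{(A_j-\av{A_j})^2}/j^2,\qquad|f'|\le N^{3/4}.
\]
Hence $\int_0^1\E\av{(A_j-\av{A_j})^2}\,du_j\le2j^2N^{3/4}$.

Adding a term to $h_N$ changes $F$ by at most $1$. So \eqref{e:var} and the Poincar\'e inequality give $\operatorname{Var}F=O(N)$. By convexity, for $0<\delta\le1$,
\[
\E|F'(u_j)-f'(u_j)|\le f'(u_j+\delta)-f'(u_j-\delta)+O(\sqrt N/\delta).
\]
For $\delta=N^{-1/8}$, the integral of the right-hand side over $[0,1]$ is $O(N^{5/8})$. Therefore
\[
\Delta_N(u):=\sum_j2^{-j}\min\Big(1,\ N^{-3/4}\,\E\av{|A_j-\E\av{A_j}|}\Big)
\]
satisfies $\int\Delta_N\,du\to0$. Let $U_N=\{u:\Delta_N(u)\le(\int\Delta_N)^{1/2}\}$, and let $u^N\in U_N$.

Let $\Phi$ be a continuous function of $\rho^N_{[n]}$. For $\theta,\chi:\Sigma^p\to\mathbb R$ and an independent uniform $I\in[N]^p$, put
\[
L_N(\Phi;\theta,\chi)=\E\,\frac{\av{\Phi\,\chi(\sigma^1_I)\prod_{l\le n}e^{\theta(\sigma_I^l)}}}{\av{e^{\theta(\sigma_I)}}^n}.
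\]
By Mecke's formula for Poisson processes,
\[
\E\av{\Phi A_j(\sigma^1)}=\gamma_{N,j}\,L_N(\Phi;\theta_j+u_j\chi_j/j,\chi_j).
\]
Since $\Delta_N(u^N)\to0$, we get
\begin{equation}\label{e:L}
L_N(\Phi;\theta,\chi)-\E\av\Phi\,L_N(1;\theta,\chi)\longrightarrow0
\end{equation}
for these arguments. The left-hand side is linear in $\chi$ and Lipschitz in $\theta$, uniformly in $N$. Every rational pair occurs with arbitrarily large $j$. Hence \eqref{e:L} holds for all $\chi$ and all $\|\theta\|_\infty\le1/10$.

Take $e^\theta=1+y\xi$ and $\chi=\zeta/(1+y\xi)$, where $\|\xi\|_\infty\le1$ and $y$ is small. Writing $\xi^l=\xi(\sigma^l_I)$ and $\zeta^l=\zeta(\sigma^l_I)$, we have
\[
L_N(\Phi;\theta,\chi)=\E\Big\langle\Phi\,\zeta^1\prod_{l=2}^n(1+y\xi^l)\Big\rangle\big(1+y\av{\xi^1}\big)^{-n}.
\]
These functions of $y$ are analytic and uniformly bounded for $|y|<1/2$. By Vitali's theorem, \eqref{e:L} holds for each Taylor coefficient.

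If the exponent $-n$ is replaced by $M-n$, the expression becomes $\E\av{\Phi\,\zeta^1\prod_{l=2}^M(1+y\xi^l)}$. So the coefficient of $y^k$ in $L_N$ is $\frac1{k!}\rs{b}\Phi K(1,b)$, where
\[
K(1,b)=\ind[1,b_1,\dots,b_k\text{ are distinct}]\cdot\E_I\big(\zeta^1\xi^{b_1}\cdots\xi^{b_k}\big).
\]
This is a continuous kernel of $\rho^N$, so the limit $\rho$ satisfies \eqref{e:RE} for it.

The replica sum is symmetric in $b_1,\dots,b_k$. By polarization we may use different functions $\xi_1,\dots,\xi_k$. If $\zeta$ and the $\xi_i$ are products of functions of single coordinates, we obtain an arbitrary product of $p$ integrals of the form $\rho\big(f_0(x^1)f_1(x^{b_1})\cdots f_k(x^{b_k})\big)$. By the monotone class theorem, \eqref{e:RE} holds for all $\Phi$ and all $K$ supported on distinct labels. Any other pattern of equalities reduces to this case with a smaller $k$. Thus $\rho$ is replica equivalent, and Theorem \ref{t:main} gives (i).

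\subsection{Proof of Theorem \ref{t:gibbs} (ii)}

Let $\hat\rho$, $D$ and $T$ be as in Subsection \ref{s:ab}. By \eqref{e:det}, the kernels of $\hat\rho$ are exactly the $D$-functions. The map $K\mapsto\overline K$ of Lemma \ref{l:sum} is characterized by \eqref{e:bar}, from which three properties follow. It is continuous in the norm $\|K\|=\max_a\E|K(a)|$. It can be carried out in stages. It sends $K(a,b)K'(a,b')$ to $\overline K(a)\overline{K'}(a)$.

\begin{lemma}\label{l:dense}
Every kernel of $\hat\rho$ is a limit in this norm of functions $\overline K$, where $K$ is a kernel of $\rho$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the class of such limits. It is linear, because a summation variable $c$ can be added by multiplying by $\ind[c=a_1]$. It is closed under limits and under $K\mapsto\overline K$, and it contains the kernels of $\rho^{(0)}$.

Suppose that it contains the kernels of $\rho^{(j)}$. For a monomial $W$ of $\rho^{(j+1)}$ of positive degree, Lemma \ref{l:subst} gives $\overline g=1$ and hence $\overline{W_\eta}\to W$. By induction on the degree, $\mathcal S$ contains all monomials, and so all kernels of $\rho^{(j+1)}$. Finally, the kernels of the $\rho^{(j)}$ are dense among those of $\hat\rho$.
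\end{proof}

For $\zeta,\xi:\Sigma^p\to\mathbb R$ with $\|\xi\|_\infty\le1/4$, consider the continuous kernels
\[
K_k(1,2,b)=\frac1{k!}\,\ind[1,2,b_1,\dots,b_k\text{ are distinct}]\cdot\E_I\big(\zeta^1\zeta^2\xi^{b_1}\cdots\xi^{b_k}\big).
\]
For the limit $\rho$, the average $\E_I$ means integration against $\rho^{\otimes p}$. By \eqref{e:bar} with $n=2$, the variable $\overline{K_k}(1,2)$ is $(-1)^k(k+1)!$ times a conditional expectation of $K_k([k+2])$. So it is bounded by $(k+1)\|\zeta\|_\infty^2\|\xi\|_\infty^k$. The series
\[
W(\zeta,\xi)=\sum_{k\ge0}\overline{K_k}(1,2)
\]
therefore converges in $L^\infty$, and its sum is continuous in $(\zeta,\xi)$.

Pass to a further subsequence along which each $u_j^N$ converges to some $u_j$, and the arrays $O^{N,j}$ converge to arrays $O^j$ jointly with $\rho^N$. Then $|O^j|\le1$ and $O=\sum2^{-j}O^j$. Put $\xi_j=e^{\theta_j+u_j\chi_j/j}-1$ and $\zeta_j=\chi_j(1+\xi_j)$, so that $\|\xi_j\|_\infty<1/4$. We claim that
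\begin{equation}\label{e:O}
O^j_{12}=W(\zeta_j,\xi_j)\quad\text{almost surely.}
\end{equation}
We drop the index $j$ from $\zeta_j$ and $\xi_j$. For continuous $\Phi$ of order $n\ge2$, Mecke's formula gives
\[
\E\av{\Phi\,O^{N,j}_{12}}=\E\Big\langle\Phi\,\zeta^1\zeta^2\prod_{l=3}^n(1+\xi^l)\Big\rangle\big(1+\av{\xi^1}\big)^{-n}+o(1).
\]
The expansion in powers of $\xi$ converges uniformly in $N$. As in Subsection \ref{s:i}, its $k$th term is $\rs{b}\Phi K_k(1,2,b)$. In the limit, $\E\,\Phi\,O^j_{12}=\E\,\Phi\,W(\zeta,\xi)$. Since $W(\zeta,\xi)$ is a function of $\rho$, it equals $\E(O^j_{12}\mid\rho)$.

For the second moment, apply Mecke's formula twice. With primes referring to an independent copy $I'$ of $I$,
\[
\E\av{(O^{N,j}_{12})^2}=\E\av{\zeta^1\zeta^2\zeta'^1\zeta'^2}\,\av{(1+\xi^1)(1+\xi'^1)}^{-2}+o(1).
\]
The double expansion in $\xi$ and $\xi'$ converges absolutely and uniformly in $N$, because $(5/4)^2-1<1$. Its term of bidegree $(k,k')$ is $\rs{b,b'}K_k(1,2,b)K_{k'}(1,2,b')$, which tends to $\E\,\overline{K_k}(1,2)\overline{K_{k'}}(1,2)$. Thus $O_{12}^j$ has the same second moment as its conditional expectation $W(\zeta,\xi)$, and \eqref{e:O} follows.

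Let $\mathcal O$ be the completed $\sigma$-algebra generated by the $O^j_{12}$, $j\in\N$. By \eqref{e:O} and continuity, $W(\zeta,\xi)$ is $\mathcal O$-measurable for all small $\zeta$ and $\xi$. So are its homogeneous parts $\overline{K_k}(1,2)$.

Now polarize in $\xi$ and in $\zeta$. The second polarization gives a kernel symmetrized in the labels $1$ and $2$. Nothing is lost by this, since every $D$-function of two labels is symmetric. As in Subsection \ref{s:i}, we conclude that $\overline K(1,2)$ is $\mathcal O$-measurable for every kernel $K$ of $\rho$. By Lemma \ref{l:dense}, so is $\ind[1\sim_m2]$ for every $m\in D$. By exchangeability and \eqref{e:det}, $\rho_{[n]}$ is a function of the variables $O^j_{ll'}$, $j\in\N$, $l<l'\le n$.

The arrays $O^j$ and $O$ are positive semidefinite. By \eqref{e:O} they agree with kernels of $\hat\rho$ off the diagonal. So they satisfy \eqref{e:GG} and are ultrametric. By Lemma \ref{l:levels}, outside a null set the events $\{O^j_{12}\ge r\}$, $j\in\N$, $r\in\mathbb Q$, are totally ordered by inclusion. Between two outcomes, no $O_{12}^j$ can then increase while another decreases. Hence the sum $O_{12}$ determines every $O^j_{12}$. This proves (ii).

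\subsection{Proof of Theorem \ref{t:gibbs} (iii)}

Let $M_t=\nu(s\mid\G_t)$ and $q(t)=\nu(M_t^2)$. Then $q$ is non-decreasing, and $R_{ll'}=q(T_{ll'})$ by \eqref{e:tree}. Let $t^*$ be the infimum of the set where $q$ equals its supremum, with $t^*=1$ if this set is empty. Since $T_{12}$ is uniform, the hypothesis says that $q$ is strictly increasing on $[0,t^*)$. So $R_{ll'}$ determines $\min(T_{ll'},t^*)$.

On $(t^*,1)$ the martingale $M_t$ equals a fixed variable $M$. Take $f_l=s$ in \eqref{e:tree}. Then $F_B=M^{|B|}$ whenever $|B|\ge2$ and $T>t^*$ on $B\times B$. Almost surely no off-diagonal entry of $T$ equals $t^*$. So every multi-overlap depends on $T$ only through the entries $\min(T_{ll'},t^*)$. For Ising spins the multi-overlaps determine $\rho_{[n]}$.

\subsection{The Potts antiferromagnet}\label{s:potts}

Here we prove Corollary \ref{c:potts}. The lower bound follows the cavity scheme of \cite{ASS}, and the upper bound is the interpolation of \cite{FL} and \cite{PT}; see \cite{CDGS} for both schemes in the Potts model. The new input is Theorem \ref{t:gibbs}(i).

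Given $P$ and $P'$, we can approximate the logarithms in $\mathcal P$ uniformly by polynomials. So $\mathcal P$ is a bounded continuous function of the law of $\rho$. By Theorem \ref{t:main}, the laws of M\'ezard--Parisi measures form a compact set in which those with finitely many steps are dense. Hence the infimum $\mathcal P^*$ in the statement is the minimum of $\mathcal P$ over this set.

\emph{Lower bound.} Let $\widetilde H_N$ be the model on $[N]$ with $\mathrm{Poisson}(\lambda N^2/(N+1))$ edges. We obtain $H_N$ from it by adding $\mathrm{Poisson}(\lambda N/(N+1))$ edges. We obtain $H_{N+1}$ from it by adding a vertex with $\mathrm{Poisson}(2\lambda N/(N+1))$ edges to $[N]$ and $\mathrm{Poisson}(\lambda/(N+1))$ loops. For fixed $u$, the perturbations $h_N$ and $h_{N+1}$ can be coupled so that the expected number of terms in which they differ is at most
\[
\sum_j\big(\gamma_{N+1,j}-\gamma_{N,j}+2p_j\gamma_{N+1,j}/N\big)=O(N^{-1/4}).
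\]
Write $f_N(u)=\E\log\sum_\sigma e^{H_N+h_N}$, and let $\tilde\rho^{N,u}$ be the replica measure of $\widetilde H_N+h_N$. Then, uniformly in $u$,
\[
f_{N+1}(u)-f_N(u)=\mathcal P(\tilde\rho^{N,u})+o(1).
\]
Theorem \ref{t:gibbs}(i), applied to $\widetilde H_N$, gives $\liminf_N\inf_{u\in U_N}\mathcal P(\tilde\rho^{N,u})\ge\mathcal P^*$. Integrating over $u$ and summing over $N$, we see that the lower limit of the free energy is at least $\mathcal P^*$.

\emph{Upper bound.} Let $\rho$ have finitely many steps. For $t\in[0,1]$, consider configurations $\tau\in\Sigma^N$ together with a column $\sigma$ of the array, and put the weight $\psi$ on each of the following edges:
\begin{itemize}
\item $\mathrm{Poisson}(t\lambda N)$ uniform edges inside $[N]$;
\item $\mathrm{Poisson}(2(1-t)\lambda N)$ edges from uniform vertices of $[N]$ to sites of the array;
\item $\mathrm{Poisson}(t\lambda N)$ edges between sites of the array.
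\end{itemize}
No site of the array is used twice. Let $\phi(t)=\E\log\sum_\tau\av{\prod\psi}$, and let $\av{\cdot}_t$ be the corresponding Gibbs average.

For $n$ replicas and $a\in\Sigma^n$, let $p(a)$ and $p'(a)$ be the frequencies of the pattern $a$ among the vertices of $[N]$ and among the sites of the array. Differentiating the Poisson laws and expanding the logarithm gives
\[
\phi'(t)=-\lambda N\sum_{n\ge1}\frac{\kappa^n}{n}\,\E\Big\langle\sum_{a\in\Sigma^n}\big(p(a)-p'(a)\big)^2\Big\rangle_t\le0.
\]
For a finite cascade, $\E\log\av{\cdot}$ is computed by averaging over the thermal noise, taking the logarithm, and applying $X\mapsto t_p^{-1}\log\E_pe^{t_pX}$ for $p=r,\dots,1$, followed by the expectation (\cite{Pbook}, Chapter 2). Here $\E_p$ integrates the $p$th coordinates of the sites. This recursion is additive over factors depending on disjoint sets of sites. Therefore
\[
\phi(0)=N\,\E\log\av Y,\qquad\phi(1)=\E\log\sum_\tau e^{H_N(\tau)}+N\,\E\log\av{Y'}.
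\]
So the free energy is at most $\mathcal P(\rho)$ for every $N$, and hence at most $\mathcal P^*$.\qed

\end{document}
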